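# Conditional independence with hidden variables is universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which classes of finite joint distributions can be defined by finitely many conditional independence statements with hidden variables. They are exactly the classes that are closed under independent products and are recursively enumerable unions of semialgebraic sets. This gives a universality theorem for discrete conditional independence models and disproves Matúš's 1999 rationality conjecture. It also shows that conditional information inequalities are undecidable for a fixed number of variables, and that the capacity region of the broadcast channel has an existential single-letter formula without cardinality bounds.

## 1. Introduction

Besag [1] drew attention to the consistency conditions among conditional probabilities. Morton [17] found a universal Gröbner basis for the relations that hold among the elementary conditional probabilities of every finite distribution. A statistical model imposes further relations. The basic one, $P(a\mid b,c)=P(a\mid c)$, is conditional independence (CI), and often some of the variables involved are hidden. We determine exactly what finitely many such relations can force on the observed variables.

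### The main theorem

All random variables take finitely many values, with no bound on the number. A *law* is the joint distribution of a tuple $X=(X_1,\dots,X_n)$, taken up to relabeling the values of each $X_i$ and discarding values of probability zero.

If $X\sim P$ and $X'\sim Q$ are independent, then $P\otimes Q$ is the law of $((X_i,X_i'))_{i\le n}$. In the *trivial law* $\mathbf 1$, all variables are constant. For a class $\mathcal C$ of laws, $\mathcal C^\otimes$ is the class of finite products of its members, including the empty product $\mathbf 1$.

A *system* is a finite set of statements $Y_A\perp Y_B\mid Y_C$ about variables $Y_1,\dots,Y_N$. The sets $A,B,C$ may overlap.

- A class $\mathcal C$ of laws of $(X_1,\dots,X_n)$ is **definable** if there is a system on $(X_1,\dots,X_n,U_1,\dots,U_m)$ such that $\mathcal C$ is the class of $X$-marginals of its solutions.
- A class $\mathcal C$ is **enumerable** if some algorithm lists semialgebraic sets of probability tables, of varying formats $d_1\times\dots\times d_n$, whose members represent exactly the laws in $\mathcal C$.

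Semialgebraic sets are always defined over $\mathbb Q$.

**Theorem 1.** *A class of laws is definable if and only if it is enumerable, contains $\mathbf 1$, and is closed under $\otimes$. More precisely, $\mathcal C^\otimes$ is definable for every enumerable class $\mathcal C$.*

Necessity is easy. CI statements hold in $\mathbf 1$ and are preserved by products. For each format of $(X,U)$ they are polynomial equations, from which $U$ can be eliminated effectively by the Tarski–Seidenberg theorem (see [8]). The content of the theorem is that there is no other obstruction.

### Consequences

**Corollary 2 (universality).** *Fix $d_1,\dots,d_n\ge2$, and let $\Delta$ be the set of tables of this format with positive one-dimensional margins. Every semialgebraic subset of $\Delta$ that is invariant under relabeling is the intersection of $\Delta$ with a definable class. There is also a definable class, with $n=1$, for which it is undecidable whether $\mathrm{Bernoulli}(1/t)$ is a member, given an integer $t\ge2$.*

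Thus any polynomial relations among conditional probabilities can be forced, up to relabeling. The second assertion shows that the alphabets of hidden variables cannot be bounded in terms of the observed alphabets, even for a fixed system.

The *CI structure* of a distribution is the set of CI statements it satisfies. Matúš [15] conjectured that every such structure is realized by a distribution with rational probabilities.

**Corollary 3 (Matúš's conjecture is false).** *For every real algebraic number $\theta$ there is a realizable CI structure such that, in every realization on any finite state spaces, $\theta$ lies in the field generated by the probabilities. This holds even if structures record only statements with $A,B,C$ pairwise disjoint.*

**Corollary 4.** *There is one fixed system $\Sigma$ for which it is undecidable, given integers $a_1,a_2,a_3$, whether $\sum_{i\le 3}a_iH(X_i)\ge0$ for all solutions of $\Sigma$.*

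**Corollary 5.** *There is one fixed system $\Sigma$ on $(X,Y_1,Y_2,U_1,\dots,U_m)$ with the following property. Take any discrete memoryless broadcast channel $p(y_1,y_2\mid x)$, with $X$ uniform on its input alphabet. Its private-message capacity region is the closure of*
$$\{(H(U_1),H(U_2)):\ (X,Y_1,Y_2,U)\text{ satisfies }\Sigma\}.$$

Proposition 12 gives such formulas for a general class of rate regions. They have no cardinality bounds, so they do not yield algorithms. They show that a fixed number of auxiliary variables with Markov constraints is, by itself, almost no restriction. This bears on Körner's question [10] of what "single-letter" should mean.

### Previous results

Li [14] and Kühne and Yashfe [11] proved that CI implication is undecidable. They encode word problems using uniform distributions, and the number of variables grows with the input. Decidability of conditional information inequalities for a fixed number of variables is listed as open in [12].

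Particular nonuniform distributions have been specified by stronger means: cardinality constraints [12], quantifier alternation [13], or exact entropy values together with an alphabet bound [18]. Li [13] described the broadcast capacity region by a first-order formula of alternation depth 17, and asked for the lowest possible level. The formula in Corollary 5 is existential, apart from the closure.

Boege [2] proved that Gaussian CI models require all real algebraic numbers. For discrete variables, a counterexample must survive every enlargement of the state spaces. Matúš's conjecture is recorded as open in [3] and [4].

Our systems are large, and their solutions have many zero probabilities. We make no claim about small numbers of variables, strictly positive joint distributions, or unconditional information inequalities.

### Plan of the proof

Call a class **bit-definable** if it can be defined by a system together with the declaration that one hidden variable $S$ is a fair bit. No system can make this declaration, because of closure under products. We show that products are the only thing lost: if $\mathcal C$ is bit-definable, then $\mathcal C^\otimes$ is definable (Sections 3 and 4). We then show that every enumerable class is bit-definable (Sections 5 and 6).

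## 2. Preliminaries

Let $|X|$ be the number of values of $X$ with positive probability. Write $X\le Y$ if $X$ is almost surely a function of $Y$. This is the CI statement $X\perp X\mid Y$. Write $X\equiv Y$ if $X\le Y$ and $Y\le X$. We often use the fact that a common function of two independent variables is constant.

Marginals of a definable class form a definable class. If $\mathcal C$ is definable, the condition "$Y$ has law in $\mathcal C$" may be used inside a system, with fresh hidden variables for each use. Witnesses can be adjoined one after another without changing the law of the existing variables.

The same holds for "given $I$, the law of $Y$ is in $\mathcal C$", meaning that this is true conditionally on every value of $I$. Add $I$ to every conditioning set, and choose witnesses separately for each value of $I$.

Write $X\preceq Y$ if there is a variable $Y'$ with
$$Y\perp X,\qquad Y'\perp X,\qquad Y'\le(X,Y),\qquad X\le(Y,Y').$$
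Part (a) below is from [19], and part (b) is a variant of a construction in [12].

**Lemma 6.** *(a) The class of uniformly distributed variables is definable.*

*(b) If $X\preceq Y$, then $|X|\le|Y|$. The converse holds when $Y$ is uniform and independent of $X$.*

*Proof.* (a) Require $X,X',X''$ to be pairwise independent, each a function of the other two. On the support, $P(x)P(x')=P(x,x',x'')=P(x')P(x'')$, so $P(x)=P(x'')$. Every pair $(x,x'')$ occurs, so $X$ is uniform. Conversely, take $X'$ to be an independent copy of $X$, and $X''=X+X'$ in a cyclic group.

(b) Conditioning on a value of $X$ gives $|Y'|\le|Y|$. Conditioning on a value of $Y$ gives $|X|\le|Y'|$. Conversely, take $Y'=X+Y$ in $\mathbb Z/|Y|$. ∎

## 3. Forcing a Boolean ring

Let $s,x,y$ be independent fair bits, with arithmetic in $\mathbb F_2$. Let $\Gamma$ be the law of $(s,x,y,x+y,sx,sy)$, and $\Gamma_0$ the law of $(s,x,sx)$. In $\Gamma^{\otimes k}$, the variables $s,x,y$ are independent and uniform on $\mathbb F_2^k$, and the operations are coordinatewise.

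**Proposition 7.** *The class $\{\Gamma\}^\otimes$ is definable. Hence so are $\{\Gamma_0\}^\otimes$ and $\{\text{fair bit}\}^\otimes$.*

*Proof.* Take five independent fair bits $\xi_1,\xi_2,\xi_3,\zeta_1,\zeta_2$, and consider the family of all Boolean functions $f$ of them. Our system has one variable $Y_f$ for each $f$, and consists of all CI statements true of this family. The observed variables are those indexed by
$$\xi_1,\quad\xi_2,\quad\xi_3,\quad\xi_2+\xi_3,\quad\xi_1\xi_2,\quad\xi_1\xi_3.$$
The defined class contains $\Gamma$, hence all its powers. Let $(Y_f)$ be any solution.

**Step 1: linear forms.** This step is a known coordinatization [6, 14, 16], of which we give a short proof.

Let $\ell,m,q$ denote nonzero linear forms in the five bits. Linearly independent forms give independent variables. If $\ell\ne m$, each of $Y_\ell,Y_m,Y_{\ell+m}$ is a function of the other two. Fix an outcome of positive probability, and say that $Y_\ell$ *vanishes* when it takes the value it has at that outcome. If $Y_\ell$ and $Y_m$ vanish, so does $Y_{\ell+m}$.

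On the event that $Y_{\ell+m}$ vanishes, $Y_\ell$ and $Y_m$ take all their values and determine each other. This gives a bijection $\phi_{\ell,m}$ from the values of $Y_\ell$ to those of $Y_m$, with inverse $\phi_{m,\ell}$.

If $\ell,m,q$ are linearly independent, then $Y_\ell$ takes every value on the event that $Y_{\ell+m}$ and $Y_{m+q}$ vanish. On that event $Y_{\ell+q}$ vanishes too, so $\phi_{m,q}\phi_{\ell,m}=\phi_{\ell,q}$. The same identity follows for $q=\ell+m$, by factoring each map through a form outside the span of $\ell,m$.

We can therefore identify all the value sets with one set $A$, with a common vanishing value $0$, so that for $\ell\neq m$,
$$Y_\ell=Y_m\iff Y_{\ell+m}=0.\tag{1}$$

Write $Y_{\ell+m}=F_{\ell,m}(Y_\ell,Y_m)$. For linearly independent $\ell,m,q$, consider an outcome with $Y_\ell=a$ and $Y_m=Y_q=b$. Applying (1) twice gives $Y_{\ell+m}=Y_{\ell+q}$. Hence $F_{\ell,m}=F_{\ell,q}$. The case $q=\ell+m$ again follows by passing through a form outside the span. So $F_{\ell,m}$ does not depend on $m$, and by symmetry it does not depend on $\ell$.

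Write this operation as $a+b$. It is commutative and associative because addition of forms is. By (1), $a+a=0$ and $a+0=a$. Thus $A$ is an $\mathbb F_2$-vector space. Since $Y_\ell+Y_m$ is independent of $Y_\ell$, the law of $Y_m$ is translation invariant.

Put $x_i=Y_{\xi_i}$, $z_i=Y_{\zeta_i}$ and $x=(x_1,x_2,x_3)$. The five variables $x_i,z_i$ are independent and uniform on $A$, and $Y_\ell=\ell(x,z_1,z_2)$.

**Step 2: nonlinear functions.** We claim that for each Boolean function $f$ of $\xi=(\xi_1,\xi_2,\xi_3)$ there is a map $\Phi_f:A^3\to A$ such that
$$Y_f\equiv\Phi_f(x),\qquad\Phi_f(0)=0,\qquad\Phi_{f+g}=\Phi_f+\Phi_g,\qquad\Phi_\ell=\ell\ \text{ for linear }\ell.\tag{2}$$

Put $\zeta_3=\zeta_1+\zeta_2$ and $z_3=z_1+z_2$. The variable $Y_{\zeta_i+f}$ is independent of $x$, and given $x$ it is equivalent to $z_i$. So we can label its values by $A$ in such a way that
$$Y_{\zeta_i+f}=G_{i,f}(x,z_i),\qquad G_{i,f}(0,a)=a.$$
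For linear $f$, including $f=0$, this is the labeling from Step 1.

The variable $Y_{\zeta_3+f+g}$ is a function of $Y_{\zeta_1+f}$ and $Y_{\zeta_2+g}$. The event $x=0$ shows that this function is the sum, on all of $A^2$. Hence, identically,
$$G_{3,f+g}(x,a+b)=G_{1,f}(x,a)+G_{2,g}(x,b).$$
Set $\Phi_f(x)=G_{3,f}(x,0)$. Taking $g=0$ and $b=a$ gives $G_{1,f}(x,a)=a+\Phi_f(x)$. Likewise $G_{2,g}(x,b)=b+\Phi_g(x)$. Additivity follows.

Finally, $Y_f\le x$ and $(z_1,Y_f)\equiv(z_1,Y_{\zeta_1+f})\equiv(z_1,\Phi_f(x))$. Since $z_1\perp x$, we get $Y_f\equiv\Phi_f(x)$. This proves (2).

**Step 3: products.** From now on $\ell,m,q$ are nonzero linear forms in $\xi$. We use the following elementary fact. If maps between $\mathbb F_2$-vector spaces satisfy $h_1(b)+h_2(c)=h_3(b+c)$, then the three maps $h_i-h_i(0)$ are equal and additive.

For $\ell\ne m$ we have $Y_{\ell m}\le(Y_\ell,Y_m)$. So $\Phi_{\ell m}(x)=M_{\ell,m}(\ell(x),m(x))$ for a map with $M_{\ell,m}(a,b)=M_{m,\ell}(b,a)$.

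Apply (2) to $\ell m+\ell q=\ell(m+q)$, with $\ell,m,q$ linearly independent. It shows that
$$b\mapsto M_{\ell,m}(a,b)-M_{\ell,m}(a,0)$$
is an endomorphism of $A$, and that it is the same for $m$ and $q$. As in Step 1, it does not depend on $m$ at all. Call it $e_\ell(a)$. The identity $\ell q+mq=(\ell+m)q$ now gives
$$e_\ell(a)+e_m(b)=e_{\ell+m}(a+b)\qquad(\ell\ne m).\tag{3}$$
Hence $e_\ell(a)=L(a)+\alpha_\ell$, where $L:A\to\operatorname{End}(A)$ is additive and does not depend on $\ell$, and $\alpha_{\ell+m}=\alpha_\ell+\alpha_m$. Since $M_{\ell,m}(a,0)=M_{m,\ell}(0,a)=\alpha_ma$, we obtain
$$M_{\ell,m}(a,b)=L(a)b+\alpha_\ell b+\alpha_ma.\tag{4}$$

Apply (2) and (4) to the Boolean identity $\ell(\ell+m)=\ell+\ell m$, at a point with $\ell(x)=a$ and $m(x)=0$. The result is $L(a)a+\alpha_ma=a+\alpha_ma$, that is,
$$L(a)a=a.\tag{5}$$

**Step 4: coordinates.** Our system contains $Y_{\ell m}\perp Y_{m+\ell m}\mid Y_\ell$, because for bits one of $\ell m$ and $m+\ell m$ is constant once $\ell$ is fixed. Condition on $\ell(x)=a$, and put $e=e_\ell(a)$. Then $eb$ and $(1+e)b$ are independent when $b$ is uniform on $A$. Their common function $(e+e^2)b$ is constant, so $e^2=e$.

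In characteristic two, idempotents whose sum is idempotent commute. By (3), $e_\ell(a)$ commutes with $e_m(b)$ for $\ell\ne m$. Since $L(a)=e_\ell(a)+e_\ell(0)$ for every $\ell$, it follows that $L(a)$ commutes with all $L(b)$ and all $\alpha_m$. So $L(a)=e_\ell(a)+\alpha_\ell$ is a sum of commuting idempotents, and is itself idempotent.

Commuting idempotents are simultaneously diagonalizable. Identify $A$ with $\mathbb F_2^k$ so that $L(a)=\operatorname{diag}(\lambda_1(a),\dots,\lambda_k(a))$ for linear forms $\lambda_j$. By (5), $\lambda_j(a)=a_j$ on the set $\{a_j=1\}$, which spans $A$. So $L(a)b$ is the coordinatewise product $ab$.

Each $\alpha_\ell$ commutes with all diagonal matrices, so it is diagonal. By additivity in $\ell$, there is $c\in A^3$ with $\alpha_\ell=L(\ell(c))$. Now (4) reads
$$\Phi_{\ell m}(x)=\ell(x+c)\,m(x+c)+\text{constant}.$$
In the coordinates $x+c$, the observed variables have law $\Gamma^{\otimes k}$. ∎

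## 4. Removing the fair bit

We will split a solution into independent factors, one for each coordinate of $S$. We must exclude an extra factor in which $S$ is constant but other variables are not. The next lemma does this by playing powers of 2 against powers of 3, in the spirit of [6].

**Lemma 8.** *There is a definable class $\mathcal A$ of pairs $(Y,S)$ such that:*

*(a) if $(Y,S)\in\mathcal A$ and $S$ is constant, then $Y$ is constant;*

*(b) every pair in which $S$ is a fair bit lies in $\mathcal A$.*

*Proof.* Require hidden variables $s,x,t,B,C$ satisfying:

- $(s,x,t)\in\{\Gamma_0\}^\otimes$ and $Y\preceq s$;
- $B$ is uniform, $B\perp t$, and $(s,x)\le(t,B)$;
- $C\in\{\text{fair bit}\}^\otimes$, $C\preceq B$, and $B\preceq(C,S)$.

(a) If $S$ is constant, then $|B|=|C|$ is a power of 2. Let $(s,x,t)\sim\Gamma_0^{\otimes k}$. Given $t=0$, the pair $(s,x)$ is uniform on $3^k$ points. It is a function of $B$, which is still uniform on all its values. So $3^k$ divides $|B|$. Hence $k=0$ and $|Y|\le|s|=1$.

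(b) Choose $k$ with $2^k\ge|Y|$, and $r$ with $2^r\le3^k<2^{r+1}$. Let $t$ consist of $k$ independent Bernoulli$(1/4)$ bits. Let $B$ be uniform on $\{00,01,10\}^k$, and let $C$ be uniform on $2^r$ points. Take these independent of each other and of $(Y,S)$. Put $(s_j,x_j)=11$ if $t_j=1$, and $(s_j,x_j)=B_j$ otherwise. All the conditions hold, by Lemma 6. ∎

**Theorem 9.** *If $\mathcal C$ is bit-definable, then $\mathcal C^\otimes$ is definable.*

*Proof.* Write $X_0=S$, and let $X=(X_0,\dots,X_n)$ in this proof. In the definition of $\mathcal C$, replace the declaration that $S$ is a fair bit by the condition $((X_1,\dots,X_n),S)\in\mathcal A$. This gives a definable class $\mathcal D$ of laws of $X$. By Lemma 8(a),

> (∗) every member of $\mathcal D$ with $X_0$ constant is trivial.

Let $\mathcal D_1$ consist of the members of $\mathcal D$ in which $X_0$ is a fair bit. By Lemma 8(b), the marginals of $\mathcal D_1$ on $(X_1,\dots,X_n)$ form $\mathcal C$. So it suffices to define $\mathcal D_1^\otimes$.

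Introduce hidden variables $x,y,z$ and seven hidden tuples
$$X^x,\ X^y,\ X^z,\ X^{00},\ X^{01},\ X^{10},\ X^{11},$$
each indexed by $0,\dots,n$. Impose the following conditions.

1. $(X_0,x,y,z,X_0^x,X_0^y)\in\{\Gamma\}^\otimes$.
2. $(x,y)\perp X$.
3. $X_i^t\le(X_i,t)$ for all $i$ and all $t\in\{x,y,z\}$.
4. Given $(x,y)$, the four tuples $X^{ab}$ are mutually independent, each has law in $\mathcal D$, and for all $i$,
$$X_i\equiv(X_i^{00},X_i^{01},X_i^{10},X_i^{11}),$$
$$X_i^x\equiv(X_i^{10},X_i^{11}),\qquad X_i^y\equiv(X_i^{01},X_i^{11}),\qquad X_i^z\equiv(X_i^{10},X_i^{01}).$$

Suppose $X\in\mathcal D_1$, with $X_0\in\{0,1\}$. Take fresh fair bits $x,y$, and put $z=x+y$. Let $X^{ab}=X$ when $(x,y)=(a,b)$, and let $X^t=X$ when $t=1$. In all other cases set these tuples to $0$. Conditions 1–4 hold. So the defined class contains $\mathcal D_1$, and therefore $\mathcal D_1^\otimes$.

Conversely, take any solution. By condition 1, we may assume that $S,x,y$ are independent and uniform on $\mathbb F_2^k$, with $z=x+y$, $X_0^x=Sx$ and $X_0^y=Sy$. Identify vectors in $\mathbb F_2^k$ with subsets of $[k]=\{1,\dots,k\}$.

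By conditions 2 and 3, substituting a fixed value $u$ for $t$ in $X_i^t$ gives a function $X_i^t(u)$ of $X_i$. Define $X_i^{ab}(u,v)$ in the same way, using condition 4. Conditioning on $(x,y)=(u,v)$ does not change the law of $X$. So the assertions of condition 4 hold unconditionally for the tuples
$$X^{ab}(u,v),\qquad X^x(u),\qquad X^y(v),\qquad X^z(u+v).$$
Moreover, $X_0^x(u)\equiv S_u$ and $X_0^y(v)\equiv S_v$, where $S_u=(S_j)_{j\in u}$.

Let $u$ and $v$ be disjoint. Then $X_0^{11}(u,v)$ is a common function of $S_u$ and $S_v$, so it is constant. By (∗), the tuple $X^{11}(u,v)$ is trivial. Hence $X^x(u)$ and $X^y(v)$ are independent, both have law in $\mathcal D$, and
$$X_i^z(u\cup v)\equiv(X_i^x(u),X_i^y(v)).$$
By (∗) again, $X^x(\emptyset)$ and $X^y(\emptyset)$ are trivial. Taking $v=\emptyset$ gives $X_i^z(u)\equiv X_i^x(u)$. Therefore
$$X_i^x([j])\equiv\bigl(X_i^x([j-1]),\,X_i^y(\{j\})\bigr),$$
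where the tuples $X^x([j-1])$ and $X^y(\{j\})$ are independent. The law of $X^y(\{j\})$ lies in $\mathcal D_1$, since its zeroth entry is equivalent to the fair bit $S_j$. By induction, $X^x([k])$ has law in $\mathcal D_1^\otimes$.

Finally, take $(u,v)=([k],\emptyset)$. Then $X_0^{10}(u,v)\equiv S$. The other three variables $X_0^{ab}(u,v)$ are functions of $S$ and independent of $S$, so they are constant. By (∗), their tuples are trivial. Thus $X_i\equiv X_i^x([k])$ for all $i$. ∎

## 5. From one bit to labels

CI statements do not refer to the names of values. With one fair bit we can nevertheless compare the values of different variables.

Let $V=(V_1,\dots,V_m)$ be variables with values in a common set. A *labeled condition* is one of the following:

- a CI statement;
- an equality in distribution, written $\approx$, between two tuples of the $V_i$;
- the assertion that a Boolean combination of equalities $V_i=V_j$ holds almost surely.

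**Proposition 10.** *For every finite list of labeled conditions, the class of laws that satisfy the list under some labeling is bit-definable.*

The coding of events below is related to the switches of [12].

*Proof.* Adding unconstrained variables, which we later hide, we may assume $m=2^r\ge4$. Repeating entries, we may assume that all tuples compared by $\approx$ have the same length $d\ge1$.

Let $S$ be the declared fair bit. Introduce $T=(T_1,\dots,T_{rd})$, and require $V,T_1,\dots,T_{rd},S$ to be mutually independent, with $V$ treated as one variable. Put $W=(V,T)$. An *event* will mean a subset of the support of $W$.

**Events.** A variable $K\le(W,S)$ *codes* the event
$$[K]=\{w:K(w,0)\ne K(w,1)\}.$$
Every event $G$ has a code, namely $S\cdot1_G$, and $S$ codes the sure event. Conditioning on each value of $W$ shows that
$$[K]\subseteq[K_1]\cup\dots\cup[K_q]\iff K\le(W,K_1,\dots,K_q),$$
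$$[K]\cap[K']=\emptyset\iff K\perp K'\mid W.$$
So we can express unions, complements, and all Boolean relations among coded events. For $X\le W$, an event is determined by $X$ exactly when it has a code $K\le(X,S)$.

For each $h$, require a variable $K_h$ with $(S,T_h,K_h)\in\{\Gamma_0\}^\otimes$. Since $|S|=2$, this law is $\Gamma_0$. So $T_h$ is a fair bit, and we can label it so that $[K_h]=\{T_h=1\}$.

Group the bits $T_h$ into indices $J=(J_1,\dots,J_d)$, which are independent and uniform on $[m]$. Any specified event determined by $J$ is a Boolean combination of the $[K_h]$.

**CI on an event.** Let $G$ be a coded event other than the sure event, and let $X,Y,Z\le W$. Say that $X\perp Y\mid Z$ holds *on $G$* if it holds under $P(\,\cdot\mid G)$, or if $G$ is empty.

We claim this is equivalent to the existence of $I,X',X''\le W$ and $K\le(I,S)$ such that $(X'',K)\in\mathcal A$ given $I$, and
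$$[K]=G^c,\qquad I\preceq S,\qquad X\le(X',X''),\qquad X'\perp Y\mid(Z,I).$$

Suppose these variables exist and $G\neq\emptyset$. The event $G$ is determined by $I$, it is not sure, and $|I|\le2$. So $G=\{I=i\}$ for one value $i$. On $G$ the variable $K$ is constant, so $X''$ is constant by Lemma 8(a). Hence $X\le X'$ on $G$, and the CI statement holds there.

Conversely, take $I=1_G$ and $K=S\cdot1_{G^c}$. Let $(X',X'')=(X,*)$ on $G$ and $(*,X)$ off $G$, where $*$ is a new symbol. On $G$, the pair $(X'',K)$ is trivial. Off $G$, it lies in $\mathcal A$ by Lemma 8(b). The other conditions are immediate, and the claim follows.

Every event on which we impose a statement below is contained in a proper event determined by $J$. So the claim always applies.

**Common labels.** Introduce $Z_1,\dots,Z_d\le W$, and require
$$Z_t\equiv V_j\ \text{ on }\{J_t=j\}\quad(\text{all }t,j),\qquad\quad Z_t\equiv Z_1\ \text{ on }\{J_t=J_1\}\quad(t\ge2).$$
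For any labeling of $V$, the variables $Z_t=V_{J_t}$ satisfy these conditions.

Conversely, since $J\perp V$, the first condition gives injections $\lambda_{t,j}$, defined on all values of $V_j$, with $Z_t=\lambda_{t,j}(V_j)$ on $\{J_t=j\}$. Every index $j$ occurs with every value of $V_j$ on $\{J_t=J_1\}$. So the second condition gives a bijection $\beta_t$ with $\lambda_{t,j}=\beta_t\lambda_{1,j}$ for all $j$. Relabel $V_j$ by $\lambda_{1,j}$ and $Z_t$ by $\beta_t^{-1}$. Then $Z_t=V_{J_t}$ for all $t$.

**The conditions.** We now express the given list for this labeling. CI statements need no translation.

For distinct index tuples $a,b\in[m]^d$, we have $V_a\approx V_b$ exactly when $(Z_1,\dots,Z_d)\perp J$ on $\{J\in\{a,b\}\}$.

For $i\ne j$, let $H=\{J_1\in\{i,j\}\}$. An event $E$ equals $\{V_i=V_j\}$ exactly when it is determined by $V$ and
$$Z_1\le V\ \text{ on }E\cap H,\qquad J_1\le(V,Z_1)\ \text{ on }E^c\cap H.$$
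Indeed, the first statement says that $V_i=V_j$ on $E$, and the second says that $V_i\ne V_j$ off $E$. We can therefore code any Boolean combination of equalities and require it to be the sure event. ∎

## 6. From labels to enumerable classes

The use of independence and equality in distribution to express real arithmetic is familiar from probabilistic team semantics [9]. Here one finite list of conditions must handle infinitely many polynomial systems. For this we use **Fagin's theorem** [7]: an isomorphism-closed class of finite structures over a fixed nonempty finite vocabulary is in NP if and only if it is defined by an existential second-order sentence.

**Proposition 11.** *Every enumerable class $\mathcal C$ is bit-definable.*

*Proof.* **Step 1: quadratic equations.** A semialgebraic set of tables is, effectively, a countable union of sets
$$\{p:h_1(p)\ge0,\dots,h_r(p)\ge0\}.$$
To see this, use disjunctive normal form, replace $h=0$ by $\pm h\ge0$, and replace $h>0$ by $jh-1\ge0$ for $j=1,2,\dots$. Using $\sum_c p_c=1$, we may take the $h_j$ to be homogeneous integer polynomials of a common degree $\delta\ge1$. Let $\kappa$ be a positive integer exceeding the sum of the absolute values of their coefficients.

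Consider $R=(X^1,\dots,X^\delta,B_1,\dots,B_r)$, where each $X^t$ is a random cell of the table and each $B_j$ is a bit. Let $w$ be the distribution of $R$, and $p$ that of $X^1$. The equations
$$P(X^1=c_1,\dots,X^{t+1}=c_{t+1})=P(X^1=c_1,\dots,X^t=c_t)\,P(X^1=c_{t+1})$$
are quadratic in $w$. They say that the $X^t$ are independent with common distribution $p$. Given these equations, each $h_j(p)$ is a linear form in $w$.

Add the linear equations $h_j(p)=\kappa P(B_j=1)$. A table $p$ extends to a solution $w$ exactly when all $h_j(p)\ge0$. Multiplying linear terms by $\sum_a w_a$ makes all the equations homogeneous quadratic.

**Step 2: finite structures.** A *presentation* is a finite set $\Omega$, with $|\Omega|\ge2$, equipped with maps $g_1,\dots,g_n:\Omega\to\Omega$ and relations $\alpha,\beta\subseteq\Omega^4$. A distribution $w$ on $\Omega$ is *admissible* if
$$\sum_{c,a,b:\ \alpha(e,c,a,b)}w_aw_b=\sum_{c,a,b:\ \beta(e,c,a,b)}w_aw_b\qquad\text{for all }e\in\Omega.\tag{6}$$
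The presentation *presents* the laws of $(g_1(R),\dots,g_n(R))$ for which $R$ has an admissible distribution.

Each system from Step 1 has this form on a large enough set $\Omega$. Move negative terms to the other side, let $e$ index the equations, and let $c$ count multiplicities. Add the equation $\sum w_a^2=0$, summed over the elements of $\Omega$ that are not values of $R$. Let $g_i$ read the $i$th coordinate of $X^1$. In the same way, a presentation can be padded to any larger size without changing the laws it presents.

So some algorithm prints presentations that together present exactly $\mathcal C$. Let $\mathcal K$ consist, for every $N$, of the structures isomorphic to the padding to size $N$ of a presentation printed within $N$ steps. The members of $\mathcal K$ also present exactly $\mathcal C$. The class $\mathcal K$ is in NP: run the algorithm for $N$ steps, then guess a printed presentation and an isomorphism.

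By Fagin's theorem and Skolemization, $\mathcal K$ is the class of reducts of the finite models of a sentence
$$\forall x_1\dots\forall x_q\ \varphi$$
in a larger finite vocabulary, with $\varphi$ quantifier-free. Add constants $0\ne1$, and replace every relation by its $\{0,1\}$-valued characteristic function. We may then assume that the vocabulary has only function symbols, with constants of arity zero. So $\varphi$ is a Boolean combination of equalities between terms.

**Step 3: labeled conditions.** By Proposition 10, it remains to describe $\mathcal C$ by labeled conditions with hidden variables. Require a variable $D$ to be uniform, and let $\Omega$ be its support.

*Membership in $\Omega$.* A variable $U$ takes values in $\Omega$ exactly when there are variables $A,B,A',B',C'$, each $\approx D$, such that
$$A'\perp B',\qquad(A',B',C')\perp(A,B,U),\qquad(A=A'\wedge B=B')\Rightarrow C'=U\ \text{ a.s.}$$
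Indeed, if $(a,b,u)$ is a value of $(A,B,U)$, then some $(a,b,c)$ with $c\in\Omega$ is a value of $(A',B',C')$. The two occur together with positive probability, so $u=c$.

Conversely, regard $\Omega$ as a cyclic group. Take fresh independent uniform variables $A,A',B'$, and put $B=A+U$ and $C'=B'-A'$. We require all variables introduced below to take values in $\Omega$.

*Function symbols.* For each symbol $f$ of arity $a$, introduce a tuple $D^f$ of $a$ independent variables, each $\approx D$, and a variable $F^f\le D^f$. Then $F^f=f(D^f)$ for a unique map $f:\Omega^a\to\Omega$. This makes $\Omega$ a structure.

For an $a$-tuple $U$ and a variable $U'$, the conditions
$$D^f\perp(U,U'),\qquad U=D^f\Rightarrow U'=F^f\ \text{ a.s.}$$
force $U'=f(U)$, because $D^f$ has full support. Conversely, they hold if $U'=f(U)$ and $D^f$ is chosen independently of $U$. By introducing one variable for each subterm, we can thus evaluate any term at random arguments.

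*The sentence.* Take independent variables $D_1,\dots,D_q$, each $\approx D$, and require $\varphi(D_1,\dots,D_q)$ almost surely. This says exactly that the structure satisfies $\forall x\,\varphi$.

*The distribution.* Take independent variables $E,C,R,R'$ with $E\approx C\approx D$ and $R\approx R'$. Require
$$(E,\alpha(E,C,R,R'))\approx(E,\beta(E,C,R,R')),\qquad X_i=g_i(R)\quad(i\le n).$$
If $w$ is the distribution of $R$, then $P(E=e,\ \alpha(E,C,R,R')=1)$ is $|\Omega|^{-2}$ times the left side of (6), and similarly for $\beta$. So the first condition says exactly that $w$ is admissible.

Every solution therefore has its $X$-marginal in $\mathcal C$. Conversely, given a law in $\mathcal C$, choose a finite model of $\forall x\,\varphi$ and an admissible $w$ presenting that law. Draw $D$, the $D^f$, the $D_j$, and $E,C,R,R'$ independently, and define the other variables as above. This gives a solution. ∎

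**Proof of Theorem 1.** Necessity was shown in Section 1. If $\mathcal C$ is enumerable, it is bit-definable by Proposition 11, so $\mathcal C^\otimes$ is definable by Theorem 9. If $\mathcal C$ also contains $\mathbf 1$ and is closed under products, then $\mathcal C=\mathcal C^\otimes$. ∎

## 7. Proofs of the corollaries

Fix a set $K\subseteq\{2,3,\dots\}$ that is recursively enumerable but undecidable. Entropy is measured in bits.

**Proof of Corollary 2.** Let $M\subseteq\Delta$ be the given set. A product of $k$ members of $M$ has $|X_i|=d_i^k$. So the definable class $M^\otimes$ meets $\Delta$ exactly in $M$. For the second assertion, apply the same argument to $\{\mathrm{Bernoulli}(1/t):t\in K\}$. ∎

**Proof of Corollary 3.** Choose $p\in(0,\tfrac12)$ with $\mathbb Q(p)=\mathbb Q(\theta)$. The set $\{p\}$ is semialgebraic. So there is a system $\Sigma$ on $Y_1,\dots,Y_N$ whose $Y_1$-marginals are exactly the powers of $\mathrm{Bernoulli}(p)$.

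In any solution with $Y_1$ nonconstant, the two largest distinct probabilities of $Y_1$ have ratio $(1-p)/p$. So the probabilities of the solution generate a field containing $\theta$. Fix one such solution $Y$. Its CI structure proves the corollary when overlapping statements are allowed.

To pass to disjoint statements we duplicate variables (compare [12]). Let $P$ be the law of the $3N$ variables $Y_i^a=Y_i$, for $a=1,2,3$. Let $(Z_i^a)$ satisfy the same disjoint CI statements as $P$. Then, for $a\ne b$, the variable $Z_i^a$ is independent of the other $3N-2$ variables given $Z_i^b$.

Let $G_i$ be the maximal common function of $Z_i^1$ and $Z_i^2$. Since $Z_i^1\perp Z_i^2\mid Z_i^3$, we have $G_i\le Z_i^3$. By symmetry, $G_i$ is the maximal common function of each of the three pairs.

The double Markov lemma [5] states that $A\perp C\mid B$ and $B\perp C\mid A$ imply $(A,B)\perp C\mid G$, where $G$ is the maximal common function of $A$ and $B$. Hence
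$$(Z_i^1,Z_i^3)\perp(\text{all other }Z_j^b)\mid G_i.\tag{7}$$

Let $Y_A\perp Y_B\mid Y_C$ belong to $\Sigma$. The disjoint statement $Z_A^1\perp Z_B^2\mid Z_C^3$ holds, and so $G_A\perp G_B\mid Z_C^3$. By (7), replacing the conditioning variables $Z_i^3$ by $G_i$, one at a time, does not change the conditional distribution of $(G_1,\dots,G_N)$. So $G_A\perp G_B\mid G_C$, and $(G_i)$ solves $\Sigma$.

If $G_1$ were constant, (7) would give $Z_1^1\perp Z_1^2$, which fails in $P$. Thus the probabilities of $G_1$ generate a field containing $\theta$. They are sums of probabilities of $Z$, which completes the proof. ∎

**Proof of Corollary 4.** For $t\in K$, let $X_1,X_2,X_3$ be independent and uniform, with entropies $1,t,t^2$. These laws form an enumerable class $\mathcal C$. Let $\Sigma$ define $\mathcal C^\otimes$. For an integer $s$, the expression
$$(s^2-1)H(X_1)-2sH(X_2)+H(X_3)$$
is additive under products, and equals $(t-s)^2-1$ on the law indexed by $t$. It is nonnegative on all solutions of $\Sigma$ exactly when $s\notin K$. ∎

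**Proposition 12.** *Assign to each law $P$ of $(X_1,\dots,X_n)$ a closed, downward closed set $\mathcal R(P)\subseteq\mathbb R^d_{\ge0}$ containing $0$. Assume:*

*(i) $\mathcal R(P)+\mathcal R(Q)\subseteq\mathcal R(P\otimes Q)$;*

*(ii) some algorithm lists pairs $(M,r)$, with $M$ a semialgebraic set of tables and $r\in\mathbb Q_{\ge0}^d$, such that $\mathcal R(P)$ is the closure of the set of $r$ listed with some $M$ containing a table of $P$.*

*Then there is a system $\Sigma$ such that, for every $P$,*
$$\mathcal R(P)=\overline{\{(H(U_1),\dots,H(U_d)):X\sim P,\ (X,U)\text{ satisfies }\Sigma\}}.$$

*Proof.* Let $\mathcal C$ be the class of laws of $(X,U_1,\dots,U_d)$ such that, for some listed pair $(M,r)$, the table of $X$ lies in $M$, and each $U_i$ is either constant or satisfies $H(U_i)<r_i$.

In each format, entropy is computable and has a computable modulus of continuity. So a strict inequality $H(U_i)<r_i$ defines an effective union of rational boxes, intersected with the simplex. Hence $\mathcal C$ is enumerable. Let $\Sigma$ define $\mathcal C^\otimes$.

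By downward closure and (i), every member of $\mathcal C^\otimes$ with $X\sim P$ has $(H(U_i))_{i\le d}\in\mathcal R(P)$. Conversely, every nonnegative real number is the entropy of a finite variable. So every $r$ listed for $P$ is a limit of such vectors. ∎

**Proof of Corollary 5.** For a law $P$ of $(X,Y_1,Y_2)$, let $\mathcal R(P)$ be the capacity region of the channel $P(y_1,y_2\mid x)$, with input alphabet the support of $X$. Using two channels in parallel gives (i).

For (ii), we use the standard multi-letter description of this region, which follows from Fano's inequality and random coding. It is the closure of the set of $r\ge 0$ with
$$r_i\le\tfrac1kI(M_i;Y_i^k)\qquad(i=1,2),$$
taken over all $k$, all independent uniform messages $M_1,M_2$, and all encoders $(M_1,M_2)\mapsto X^k$.

For each such choice, the right sides are computable continuous functions of the table wherever the $X$-margin is positive. List the rational vectors $r$ and the rational boxes in that domain on which one can certify, for each $i$, that $r_i=0$ or that the inequality is strict. This gives (ii), and Proposition 12 applies. ∎

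Proposition 12 also applies to the zero-error capacity $\log\Theta(G)=\sup_k\frac1k\log\alpha(G^{\boxtimes k})$, where $G$ is the confusability graph of a channel and $\alpha$ is the independence number. This quantity depends only on the support of the table, is superadditive, and is approximable from below. It is therefore the supremum of $H(U_1)$ over the solutions of one fixed system with the given channel as marginal.
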